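\documentclass[12pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\XX}{\mathbb X}
\newcommand{\UU}{\mathbb U}
\newcommand{\WW}{\mathbb W}
\newcommand{\tZ}{\widetilde{\mathbb Z}}
\newcommand{\fC}{\mathfrak C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\hyp}{\mathsf H}
\newcommand{\e}{\mathbf e}
\renewcommand{\H}{\mathrm H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
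\DeclareMathOperator{\Ad}{Ad}

\title{Rigidity of Pauli stabilizer codes\\under non-Clifford circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compare the algebraic classification of translation invariant Pauli stabilizer codes with their classification under general local circuits. Codes are only required to have a unique ground state in infinite volume, so fractons are allowed. We prove that all charge modules of Ruba and Yang are invariant under translation invariant finite depth circuits and quantum cellular automata, Clifford or not, in every spatial dimension $D$ and for all qudit dimensions. When the prime factors of the qudit dimensions exceed $D$, we obtain a complete classification. One ground state can be prepared from another by a translation invariant finite depth circuit, with ancillas and discarding allowed, if and only if the stabilizer lattice of the first embeds isometrically in that of the second, up to trivial summands. In particular the whole complex of charges, together with its braiding, is an invariant of the state. A known qubit example shows that some restriction on the primes is necessary. The proof uses homotopy theory to linearize commutator phases between two unrelated systems of Pauli operators.
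\end{abstract}

\tableofcontents

\section{Introduction}

A translation invariant Pauli stabilizer code can be encoded in a submodule of a symplectic module over a ring of Laurent polynomials \cite{Haah13}. This description covers toric codes and fracton models alike, and it has led to many computable invariants. Ruba and Yang \cite{RY} introduced the charge modules $Q^0,Q^1,\dots$, which describe point-like and extended excitations, and asked how far such invariants determine a code. Shirley, Wickenden, Yang, Beaudry and Hermele \cite{SWYBH} combined the charge modules into a self-dual complex, which also remembers how they are glued together. There are now algebraic classifications of planar codes with prime qudits \cite{Haah21}, of prime-qudit codes with mobile excitations up to gapped interfaces \cite{YY}, and of CSS codes in every dimension \cite{Song1,WWSBH}.

All these constructions depend on a choice of Pauli operators, which is not part of the definition of a phase of matter. A finite depth circuit may take one stabilizer state to another without respecting that choice at all. One therefore has to ask whether the algebra classifies the states or only their presentations. The module $Q^0$ of superselection sectors is known to be an invariant of the state, and \cite[Conjecture 1.1]{SWYBH} predicts the same for the whole self-dual complex. Song \cite{Song2} determined which CSS codes can be converted to toric codes by general circuits. He also found two six-dimensional qubit codes which have non-isomorphic complexes and are nevertheless related by a circuit of Toffoli gates, and he asked whether any feature of the gluing can distinguish fracton orders.

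In this article we study that problem for all translation invariant codes with a unique ground state in infinite volume. We say that one state reduces to another if the second can be prepared from the first by adding ancillas, applying a translation invariant finite depth circuit, and discarding qudits. The gates are arbitrary. Our first result, Theorem \ref{thm:charges}, holds in every dimension $D$ and for all qudits: each charge module of the second code is a direct summand of the corresponding module of the first. Hence every $Q^i$ is an invariant of the state.

Our main result is Theorem \ref{thm:main}. Lifting exponents of Pauli operators to integers turns a code into a self-dual lattice $L$ over $\ZZ[\ZZ^D]$. Suppose that all primes dividing the qudit dimensions exceed $D$. Then a reduction exists if and only if the second lattice embeds isometrically in the first one, enlarged by hyperbolic planes. Two states reduce to each other if and only if their lattices are isometric up to projective unimodular summands. So in this range every local conversion can be replaced by a linear one. The self-dual complex is invariant under translation invariant circuits, as predicted in \cite{SWYBH}, and for such circuits the answer to Song's question is that all of the gluing matters. His qubit example shows that the hypothesis on primes cannot be omitted.

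The idea of the proof is as follows. A reduction puts two systems of Pauli operators in one algebra, and infinite products of stabilizers from both systems preserve the same state. If two such products cross in a bounded region, their commutator acts on the state by a phase. Invariants built from crossing operators go back to \cite{Haah16}, and their relation with cohomology of Eilenberg--MacLane spaces is studied in \cite{KLXHC,Xue}. We show that the crossing phases come from a single local bilinear form. To do so we organize the symmetries of the state into a simplicial group, and separate linear from nonlinear terms by their weights under power maps. The weights that occur are at most $D$, which is the origin of the bound on primes.

Section 2 describes codes by lattices. Section 3 identifies each $Q^i$ with a group of symmetry operators, with no assumption of mobility. Section 4 introduces crossing phases and proves invariance of charge modules. Section 5 proves that crossing phases are linear, and Section 6 derives the classification. Section 7 gives codes which have equal charge modules and are distinguished by our theorem. The homotopy theory we need is collected in Appendix A.

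Several questions remain open. We treat only strictly local operations which are periodic in space, so quasi-local evolutions and aperiodic circuits are not covered. Since discarding is allowed, codes without charges count as trivial, and we do not decide which of them can be disentangled unitarily. Finally, we do not know a complete invariant at the primes $p\le D$, or whether the bound $p>D$ is optimal.

\section{Stabilizer codes and self-dual lattices}

We work in the setting of \cite{RY}, except that exponents of clock and shift matrices are kept as integers. This treats all qudit dimensions at once and makes resolutions finite.

Throughout, $\Lambda=\ZZ^D$ with $D\ge2$, and $A=\ZZ[\Lambda]$. A bar denotes the antipode, and $M^*=\Hom_A(\overline M,A)$. For a free module $M$, we write $\widehat M$ for the module of formal series with unrestricted support, and $x_B$ for the restriction of a series $x$ to $B\subset\Lambda$. An object is \emph{periodic} if it is fixed by a finite index subgroup of $\Lambda$. Characters take values in $\QQ/\ZZ$. We put $\e(\theta)=\exp(2\pi \mathrm i\theta)$ and $[a,b]=aba^{-1}b^{-1}$.

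Each site carries qudits of dimensions $n_1,\dots,n_q\ge1$, with a common multiple $n$. Let $\cA$ be the algebra of local operators. An element $v$ of $\Pi=A^{2q}$ determines a Pauli operator $T(v)$, the product of the matrices $X^aZ^b$ prescribed by $v$. Let $\omega$ be the anti-Hermitian form on $\Pi\otimes\QQ$ which pairs the two basis vectors of the $j$-th qudit to $1/n_j$. Its scalar part $\omega_0$ satisfies $[T(v),T(w)]=\e(\omega_0(v,w))$. For $M\subset\Pi$ we put $M^\perp=\{v\in\Pi\otimes\QQ:\omega(M,v)\subset A\}$.

\begin{defn}
A \emph{Lagrangian code} $\fC$ is a submodule $L\subset\Pi$ with $L^\perp=L$. A \emph{ground state} is a translation invariant state $\psi$ on $\cA$ with $|\psi(T(l))|=1$ for all $l\in L$.
\end{defn}

We have $n\Pi\subset\Pi^\perp\subset L$, and $L/\Pi^\perp\subset\Pi/\Pi^\perp$ is a Lagrangian code in the sense of \cite{RY}. The form $\omega$ identifies $L$ with $L^*$. A qudit of any dimension in the state $|0\rangle$ has the lattice $\hyp=A^2$ with the standard hyperbolic form.

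A ground state vanishes on $T(v)$ for $v\notin L$, so it is pure. We denote its GNS vector by $\Psi$. If $n$ is odd, Pauli operators have rescaled versions $W(v)$ with $W(v)W(w)=\e(\frac12\omega_0(v,w))W(v+w)$, where the half is taken in $\ZZ[1/n]/\ZZ$. The \emph{standard} ground state is then defined by $\psi(W(l))=1$ for $l\in L$.

With $R=A/nA$, the charge modules are
\begin{equation}
Q^i=\Ext_R^{i+1}(\overline{\Pi/L},R)\cong\Ext_A^{i+2}(\overline{\Pi/L},A)\cong\Ext_A^{i+1}(\overline L,A),\qquad i\ge0 .
\end{equation}
They are killed by $n$. By \cite[Proposition 25]{RY}, their Krull dimensions satisfy
\begin{equation}\label{eq:dim}
\dim Q^i\le D-2-i,\qquad\text{and}\qquad Q^i=0\ \text{ for } i>D-2 .
\end{equation}

Choose a finite free resolution $F_\bullet$ of $L$, with augmentation $\sigma:F_0\to L$. Let $l_j$ be the images of the basis vectors of $F_0$, and let $\sigma^\dagger:L\to F_0^*$ be the adjoint of $\sigma$. Splicing the resolution with its dual, as in the Horrocks correspondence \cite{Horrocks}, gives a self-dual complex
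\begin{equation}
K:\qquad\cdots\to F_1\to F_0\xrightarrow{\ \sigma^\dagger\sigma\ }F_0^*\to F_1^*\to\cdots,\qquad K^0=F_0^* .
\end{equation}
Its cocycles of degree zero form the module $L$. Its cohomology is $Q^{k-1}$ in degrees $k\ge1$ and vanishes in other degrees. Up to regrading and quasi-isomorphism, $K$ is the fusion complex of \cite{SWYBH}.

Data of a second code will be marked with primes. A module map $\phi:L'\to L$ has an adjoint $\phi^\dagger:L\to L'$, and both are given by matrices over $\QQ[\Lambda]$. Lifting them to the resolutions extends $\phi$ to a chain map $K'\to K$, which induces maps $\phi_*:Q'^i\to Q^i$. We will use the standard fact that an endomorphism of a bounded complex of free modules which vanishes on cohomology has a null-homotopic power. In particular some power of $n$ is null-homotopic on $K$.

\begin{lem}\label{lem:periodic}
\begin{enumerate}
\item Let $M$ be a finitely generated $A$-module. Every finite subset of $M$ embeds in a finite quotient module, and every periodic character of a submodule extends to a periodic character of $M$.
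\item Let $C$ be a complex of submodules of finitely generated free modules, on which some nonzero integer is null-homotopic. Every periodic homomorphism $\eta$ from the cocycles of $C^0$ to $\ZZ$ extends to a periodic homomorphism $C^0\to\ZZ$.
\end{enumerate}
\end{lem}
\begin{proof}
1. Maximal ideals of $A$ have finite index, so the first claim follows from Krull's intersection theorem. A periodic character of $M'\subset M$ vanishes on $IM'$ for some ideal $I$ of finite index. By the Artin--Rees lemma it vanishes on $M'\cap I^kM$ for some $k$, so it extends to the finite group $M/I^kM$.

2. Let $d\kappa+\kappa d=N\ne0$. Then $\eta_1=\eta\circ d\kappa/N$ is a periodic rational extension of $\eta$. Modulo $\ZZ$ it vanishes on cocycles, so it equals $\chi\circ d$ for a periodic character $\chi$ of $dC^0$. Extend $\chi$ to the free module containing $C^1$ and lift it to a periodic rational functional $\widetilde\chi$. Then $\eta_1-\widetilde\chi\circ d$ is the required extension.
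\end{proof}

\begin{defn}
A \emph{symmetry} is a series $x\in\widehat\Pi$ with $\omega_0(l,x)\in\ZZ$ for all $l\in L$. The module of symmetries is denoted by $\cX$.
\end{defn}

Every homomorphism $L\to\ZZ$ is $\omega_0(\cdot,x)$ for a unique rational series $x$, and $x$ is integral because $\Pi^\perp\subset L$. Thus $\cX=\Hom_\ZZ(L,\ZZ)$.

\begin{lem}\label{lem:products}
Every symmetry is of the form $\sigma f$ with $f\in\widehat F_0$. If the symmetry is periodic, then $f$ can be chosen periodic.
\end{lem}
\begin{proof}
We have to extend a homomorphism $L\to\ZZ$ to $K^0$. This is possible because $K^0/L\subset K^1$ is a free abelian group. In the periodic case apply Lemma \ref{lem:periodic} to $K$.
\end{proof}

\section{Topological charges and symmetries}

For codes with mobile excitations, an element of $Q^i$ gives an operator supported near an $(i+1)$-dimensional plane \cite{RY}. Fractons make such a narrow support impossible in general. We show that the correspondence survives if the operator is only required to cross a generic plane of complementary dimension in a bounded set. A different interpretation of the higher charge modules is given in \cite{SWYBH}.

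Fix a basis of $\Lambda$, with corresponding variables $z_1,\dots,z_D$. Let $0\le i\le D-2$ and $s=i+1$. We consider the plane $V=\{\lambda:\lambda_1=\dots=\lambda_s=0\}$ and the slabs $S_k=\{\lambda:|\lambda_1|,\dots,|\lambda_s|\le k\}$.

\begin{defn}
A series is \emph{planar} if it is supported in a slab. It is \emph{transversal} if its support meets every slab in a finite set.
\end{defn}

Let $\epsilon_t$ denote restriction of a series to the half-space $\lambda_t\ge0$, and put
\begin{equation}
\delta=(d\epsilon_1-\epsilon_1d)\cdots(d\epsilon_s-\epsilon_sd)\,\sigma^\dagger:\ \cX\to\widehat K^s .
\end{equation}
Each bracket has finite range and acts only near a coordinate hyperplane. Hence $\delta x$ depends only on the restriction of $x$ to a fixed slab, and it has finite support if $x$ is transversal. Moreover, $\delta$ commutes with translations by $V$. Physically, $\delta x$ is the charge found at the corner when $x$ is cut to an orthant.

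\begin{prop}\label{prop:corner}
The basis of $\Lambda$ can be chosen, simultaneously for all $i$ and any finite set of codes, so that $\delta$ induces a surjective $A$-linear map $\partial$ from transversal symmetries to $Q^i$. Its kernel consists of the symmetries $\sigma f$ with $f$ transversal, and $\partial\phi=\phi_*\partial$ for every $\phi:L'\to L$.
\end{prop}
\begin{proof}
We use Noether normalization and the vanishing of homology with coefficients in one-sided series, as in \cite{BS}. For a prime $p\mid n$, let $\mathfrak a\subset\FF_p[\Lambda]$ be the annihilator of $Q^b/pQ^b$. We choose the basis so that, for every $t\le b+2$, the ideal $\mathfrak a$ contains a polynomial in $z_t,\dots,z_D$ whose lowest and highest coefficients in $z_t$ are monomials.

To do so, take a nonzero element of $\mathfrak a$ and choose the coordinate $\lambda_1$ to be injective on its support. Then $\FF_p[\Lambda]/\mathfrak a$ is finite over the subring generated by $z_2^{\pm1},\dots,z_D^{\pm1}$, and we repeat with the intersection of $\mathfrak a$ and $\FF_p[z_2^{\pm1},\dots,z_D^{\pm1}]$. By \eqref{eq:dim} the ideal stays nonzero for $b+2$ steps. Finitely many ideals can be treated at once.

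For a module $M$ over $\ZZ[z_{t+1}^{\pm1},\dots,z_D^{\pm1}]$, let $M\{z_1,\dots,z_t\}$ consist of all formal series in $z_1^{\pm1},\dots,z_t^{\pm1}$ with coefficients in $M$. There is an exact sequence
\begin{equation}\label{eq:MV}
0\to M[z_t^{\pm1}]\{z_1,\dots,z_{t-1}\}\to N_t\to M\{z_1,\dots,z_t\}\to0,
\end{equation}
where $N_t=\big(M((z_t))\oplus M((z_t^{-1}))\big)\{z_1,\dots,z_{t-1}\}$.

Let $t\le b+2$. After rescaling, the polynomial chosen above lifts to an element of $A$ which acts invertibly on either given summand of $N_t$. As $Q^b$ is filtered by quotients of the modules $Q^b/pQ^b$, all $\Tor^A_j(Q^b,N_t)$ vanish. By induction using \eqref{eq:MV},
\[
\Tor^A_j(Q^b,M\{z_1,\dots,z_t\})=0\qquad\text{for } j<t\le b+2 .
\]
If $t>b+2$, then $N_t$ is itself of the form $M'\{z_1,\dots,z_{b+2}\}$. So in all cases $\Tor_j^A(Q^b,N_t)=0$ for $j\le b+1$. The spectral sequence $\Tor_j^A(Q^b,N_t)\Rightarrow\H^{b+1-j}(K\otimes_AN_t)$ gives $\H^k(K\otimes_AN_t)=0$ for $k\ge0$.

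Put $A_t=\ZZ[z_{t+1}^{\pm1},\dots,z_D^{\pm1}]\{z_1,\dots,z_t\}$. The connecting maps of \eqref{eq:MV} are now isomorphisms
\[
\H^0(K\otimes_AA_s)\cong\H^1(K\otimes_AA_{s-1})\cong\dots\cong\H^s(K)=Q^i .
\]
They commute with chain maps, and on cocycles they are given by $d\epsilon_t-\epsilon_td$. Finally, $A_s$ is the module of transversal series, so the first group consists of transversal symmetries modulo those of the form $\sigma f$ with $f$ transversal.
\end{proof}

From now on such a basis is fixed. If $y$ is a planar symmetry and $x$ a transversal one, then $\omega_0(y,x)$ is a finite sum. It is an integer if $x=\sigma f$ with $f$ transversal. We may therefore define the braiding
\begin{equation}
\langle y,\partial x\rangle=\omega_0(y,x)\in\QQ/\ZZ .
\end{equation}

Let $E_k$ be the group of elements of $\Pi$ supported in $S_k$, modulo restrictions to $S_k$ of elements of $L$. Its characters are exactly the maps $\omega_0(y,\cdot)$, where $y$ is a symmetry supported in $S_k$. We call a homomorphism $\theta$ from planar symmetries to $\mathbb R/\ZZ$ \emph{local} if it vanishes on $L$ and, for every $k$, on all symmetries supported in $S_k$ away from some finite set.

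\begin{prop}\label{prop:braiding}
Every local homomorphism is $\langle\cdot,q\rangle$ for a unique $q\in Q^i$.
\end{prop}
\begin{proof}
For large $k$, the class $\partial x$ depends only on the image of $x$ in $E_k$. So every character of $Q^i$ extends to $E_k$ and has the form $\langle y,\cdot\rangle$. This proves uniqueness.

A local $\theta$ defines a continuous character of the compact group dual to $E_k$, hence an element of $E_k$. These elements are compatible as $k$ grows. We can lift them inductively to the restrictions of a single transversal series $x\in\widehat\Pi$, and then $\theta=\omega_0(\cdot,x)$ modulo $\ZZ$. As $\theta$ vanishes on $L$, the series $x$ is a symmetry.
\end{proof}

\section{Local operations on stabilizer states}

In this section we define the operations under which codes are compared, and we prove that charge modules survive them.

\begin{defn}
Let $\fC,\fC'$ be Lagrangian codes with ground states $\psi,\psi'$. Add to $\fC$ finitely many ancillas per site, of any dimensions, in the state $|0\rangle$. A \emph{reduction} from $\fC$ to $\fC'$ is a unital $*$-homomorphism $\alpha:\cA'\to\cA$ which commutes with translations, enlarges supports by at most a fixed distance $r$, and satisfies $\psi\circ\alpha=\psi'$. The codes are \emph{equivalent} if reductions exist in both directions.
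\end{defn}

States related by a translation invariant finite depth circuit or quantum cellular automaton are equivalent. Conversely, every reduction is a finite depth circuit followed by discarding. Indeed, the gates which swap the image of a site under $\alpha$ with a fresh copy of that site are local and commute, as in \cite{ANW}.

We fix a reduction and regard the ancillas as part of $\fC$. This adds copies of $\hyp$ to $L$ and does not change $Q^i$. Put $T'=\alpha\circ T$. For $x\in\cX$ and $x'\in\cX'$, the limits
\[
\gamma_x=\lim_B\Ad T(x_B),\qquad\gamma_{x'}=\lim_B\Ad T'(x'_B)
\]
over finite sets $B$ are automorphisms of $\cA$. By Lemma \ref{lem:products}, on any local operator each of them agrees with conjugation by a stabilizer. Hence they preserve $\psi$, and they are implemented by unitaries $U_x,U_{x'}$ fixing $\Psi$. For finite $B$ we put
\begin{equation}
u_{x,x'}(B)=[T(x_B),T'(x'_B)] .
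\end{equation}
The \emph{overlap} of $x$ and $x'$ is the set of sites which lie in the support of one of them and within distance $r$ of the support of the other. Sites outside the overlap do not affect $u_{x,x'}(B)$.

Suppose that one of $x,x'$ is planar and the other transversal, or that one has finite support. Then $u=u_{x,x'}(B)$ is independent of large $B$, and $\Ad u=[\gamma_x,\gamma_{x'}]$. As $\psi$ is pure, we can define the \emph{crossing phase} $\theta(x,x')\in\mathbb R/\ZZ$ by $u\Psi=\e(\theta(x,x'))\Psi$.

\begin{lem}\label{lem:eigen}
Let $v'\in\Pi'$ agree with $x'$ within distance $3r$ of the support of $x$. Let $v\in\Pi$ agree with $x$ within distance $3r$ of the support of $x'$. Then
\[
U_xT'(v')\Psi=\e(\theta(x,x'))\,T'(v')\Psi,\qquad U_{x'}T(v)\Psi=\e(-\theta(x,x'))\,T(v)\Psi .
\]
In particular $\theta$ is additive in each argument, and it vanishes if $x\in L$ or $x'\in L'$.
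\end{lem}
\begin{proof}
With $b=T'(v')$ we have $\gamma_x(b)=ub$. The operator $u$ is supported within distance $2r$ of the support of $x$, so $b^{-1}ub=\gamma_{x'}^{-1}(u)$. Therefore $U_xb\Psi=b\,\gamma_{x'}^{-1}(u)\Psi=\e(\theta)b\Psi$. The second identity is proved in the same way.
\end{proof}

For transversal $x'$, the map $y\mapsto\theta(y,x')$ on planar symmetries is local. It vanishes if $x'=\sigma'f$ with $f$ transversal, since $f$ may be replaced by its restriction to a large slab. The same holds with the two codes interchanged. By Propositions \ref{prop:corner} and \ref{prop:braiding}, there are unique maps $\nu:Q'^i\to Q^i$ and $\mu:Q^i\to Q'^i$ such that
\begin{equation}\label{eq:numu}
\theta(y,x')=\langle y,\nu\,\partial x'\rangle,\qquad\theta(x,y')=-\langle y',\mu\,\partial x\rangle
\end{equation}
for planar $y,y'$ and transversal $x,x'$. They are $A$-linear because $\theta$ is translation invariant.

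\begin{theorem}\label{thm:charges}
For every reduction and every $i$ we have $\mu\nu=1$, so $Q'^i$ is a direct summand of $Q^i$. Equivalent Lagrangian codes have isomorphic charge modules.
\end{theorem}
\begin{proof}
Let $y'\in\cX'$ be planar and $x'\in\cX'$ transversal. Choose a transversal $x\in\cX$ with $\partial x=\nu\,\partial x'$. Take $k$ such that $S_k$ contains the $3r$-neighborhood of the support of $y'$. Let $v'$ be the restriction of $x'$ to $S_{k+3r}$, and put $\Phi=T'(v')\Psi$. Then
\[
U_{y'}\Phi=\e(\langle y',\partial x'\rangle)\Phi,\qquad U_y\Phi=\e(\omega_0(y,x))\Phi
\]
for every $y\in\cX$ supported in $S_k$. The first identity is the Pauli commutation rule. The second follows from Lemma \ref{lem:eigen} and \eqref{eq:numu}.

Pauli operators span $\cA$, so some vector $T(v)\Psi$ is not orthogonal to $\Phi$. It is an eigenvector of $U_y$ with eigenvalue $\e(\omega_0(y,v))$. Hence $v$ and $x$ have the same image in $E_k$. After adding an element of $L$ to $v$, we may assume that $v=x$ on $S_k$. By Lemma \ref{lem:eigen}, $T(v)\Psi$ is then an eigenvector of $U_{y'}$ with eigenvalue $\e(\langle y',\mu\,\partial x\rangle)$. Non-orthogonal eigenvectors of a unitary have equal eigenvalues, so $\langle y',\mu\nu\,\partial x'\rangle=\langle y',\partial x'\rangle$ for all $y'$. Thus $\mu\nu=1$.

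For equivalent codes, $Q^i$ and $Q'^i$ are summands of each other. A surjective endomorphism of a Noetherian module is injective, so the complements vanish.
\end{proof}

\section{Linearity of crossing phases}

If $\alpha$ is Clifford, crossing phases are values of a translation invariant bilinear form. The phase per period of a periodic pair then depends only on its two-point correlation function. We now show that this remains true for every $\alpha$, away from small primes. In this section $\psi$ is the product of a standard ground state and the state of the ancillas.

\begin{defn}
A \emph{periodic crossing} $(x,x',\Gamma)$ consists of a finite index subgroup $\Gamma\subset\Lambda$ and $\Gamma$-invariant symmetries $x\in\cX$, $x'\in\cX'$. We require that their overlap lies in $\Gamma+O$ for a finite set $O$, and that the distance between distinct $\Gamma$-translates of $O$ exceeds $2r$ plus the largest diameter of a generator $l_j$.
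\end{defn}

For a periodic crossing we have
\begin{equation}\label{eq:factor}
u_{x,x'}(B)=\prod_{g\in\Gamma}u_{x,x'}(B\cap(g+O)) .
\end{equation}
The product of all $\Ad u_{x,x'}(g+O)$ preserves $\psi$, and no translate of a generator $l_j$ meets two factors. So each factor preserves $\psi$, and we define $\theta_\Gamma(x,x')$ by $u_{x,x'}(O)\Psi=\e(\theta_\Gamma(x,x'))\Psi$.

Conjugation of $u_{x,x'}(O)$ by $T(x_O)$ or by $T'(x'_O)$ agrees with $\gamma_x$ or $\gamma_{x'}$. Expanding commutators of powers therefore gives $\theta_\Gamma(tx,t'x')=tt'\theta_\Gamma(x,x')$ for integers $t,t'$. In particular $n\theta_\Gamma=0$.

\begin{prop}\label{prop:linear}
Let $(x_k,x'_k,\Gamma_k)$ be finitely many periodic crossings with phases $\theta_k$. If
\begin{equation}\label{eq:corr}
\sum_k\sum_{g\in\Lambda/\Gamma_k}gx_k\otimes gx'_k=0\qquad\text{in }\cX\otimes_\ZZ\cX',
\end{equation}
then no prime $p>D$ divides the order of $\sum_k\theta_k$.
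\end{prop}

The proof occupies the rest of this section.

\subsection{The simplicial group of symmetries}

An automorphism has no phase, so we work with symmetries together with all their truncations.

\begin{defn}
A \emph{local family} of range $\rho$ assigns a unitary $u(B)\in\cA$ to each finite $B\subset\Lambda$, with $u(\emptyset)=1$. Each increment
\[
u_\lambda(B)=u(B\cup\{\lambda\})\,u(B\setminus\{\lambda\})^{-1}
\]
must be supported in the ball of radius $\rho$ about $\lambda$, and depend only on the part of $B$ in that ball.
\end{defn}

Examples are $B\mapsto T(x_B)$ and $B\mapsto T'(x'_B)$. Let $a$ be a local operator. Build $B$ by first adding the sites farther than $\rho$ from the support of $a$. Their increments commute with $a$. Hence $\Ad u(B)$ enlarges supports by at most $2\rho$, and its action on $a$ is determined by nearby increments and the nearby part of $B$.

The same is true of its inverse. Indeed, $\Ad u(B)^{-1}(a)$ commutes with all operators farther than $2\rho$ from $a$, so it is the unique operator in that neighborhood which is mapped to $a$. For $\lambda\notin B$ we have
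\[
(uv)_\lambda(B)=u_\lambda(B)\cdot\Ad u(B)\big(v_\lambda(B)\big),\qquad(u^{-1})_\lambda(B)=\Ad u(B)^{-1}\big(u_\lambda(B)^{-1}\big).
\]
So local families form a group under pointwise multiplication, and the group operations are local in terms of increments. Each family defines an automorphism $\gamma_u=\lim_B\Ad u(B)$.

Local families can be glued. Local increments define a family as soon as the result of adding two sites does not depend on their order. This condition is automatic for sites at distance greater than $2\rho$.

Suppose that the increments of $u$ and $u'$ agree outside a finite set. Then $u/u':=u(B)u'(B)^{-1}$ is independent of large $B$, as one sees by adding the sites of that set last. We have $(uv)/(u'v')=\gamma_u(v/v')\cdot(u/u')$. Consider the pairs $(u,u')$ for which $\gamma_u$ and $\gamma_{u'}$ preserve $\psi$. They form a group, $u/u'$ acts on $\Psi$ as a scalar, and
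\begin{equation}\label{eq:hom}
(u,u')\mapsto\psi(u/u')\quad\text{is a homomorphism to }\mathrm U(1).
\end{equation}

\begin{defn}
Let $\GG_k$ be the group of maps $c\mapsto u^c$ from colorings $c:\Lambda\to\{0,\dots,k\}$ to local families of a common range $\rho$, such that:
\begin{enumerate}
\item the increments of $u^c$ at $\lambda$ depend only on the colors within distance $\rho$ of $\lambda$;
\item the map commutes with a finite index group of translations;
\item every $\gamma_{u^c}$ preserves $\psi$;
\item $\psi(u^c/u^{c'})=1$ whenever $c$ and $c'$ differ at one site.
\end{enumerate}
The range may depend on the element. Composition of colorings with order-preserving maps makes $\GG$ a simplicial group with an action of $\Lambda$. Its identity component is denoted by $\GG^0$.
\end{defn}

Let $\cE$ be the barycentric subdivision of the unit cubical structure on $\mathbb R^D$. The type of a vertex is the dimension of the cube of which it is the center, and we order the vertices of each simplex by type. For a simplicial group $\mathbb K$ with an action of $\Lambda$, let $\cS(\mathbb K)$ be the group of equivariant homotopy classes of equivariant maps $\cE\to\mathbb K$. An invariant vertex defines a constant map, and so an element of $\cS(\mathbb K)$.

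\begin{lem}\label{lem:torus}
Let $\zeta$ be a root of unity. If the invariant vertex $B\mapsto\zeta^{|B|}$ is trivial in $\cS(\GG)$, then $\zeta=1$.
\end{lem}
\begin{proof}
Let $h:\cE\times\Delta^1\to\GG$ be an equivariant homotopy from $1$ to this vertex. There are finitely many orbits of nondegenerate simplices, so all values of $h$ have a common range $\rho$ and are fixed by a common subgroup $N\Lambda$. We may assume $\zeta^N=1$. Take a large integer $m\equiv1\pmod N$.

On the torus $Y=\Lambda/m\Lambda$, the operators $W(l)$, for $l$ in the image of the stabilizer lattice without ancillas, form a group containing no nontrivial scalars. So they have a common fixed vector. Tensoring with the ancillas gives a unit vector $\Psi_Y$. A Pauli operator supported in a ball of radius $2\rho$ is either a stabilizer up to phase or fails to commute with a nearby generator. Hence, for large $m$, the vector $\Psi_Y$ agrees with $\psi$ on such balls.

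For $\lambda\in\Lambda$, let $c(\lambda)$ be the vertex of $\cE$ with the largest barycentric coordinate at $\lambda/m$, with ties broken by type. Then $c(\lambda+mg)=c(\lambda)+g$ for $g\in\Lambda$. For large $m$, every ball of radius $10\rho$ is mapped into the vertex set of one simplex. Pass from the coloring $(c,0)$ to $(c,1)$ by changing one site of $Y$ at a time, in order of decreasing type of $c(\lambda)$. With this order, at each step the colors used on such a ball, before and after the change, lie in one simplex $\tau$ of $\cE\times\Delta^1$.

For each intermediate coloring, define the increments at $\lambda$ using $h(\tau)$, where $\tau$ is any simplex containing the nearby colors. The result does not depend on $\tau$ because $h$ is simplicial. The increments glue to a local family, since the condition for two nearby sites can be checked in a single simplex. They are $m\Lambda$-periodic because $h(\tau+g)=g\cdot h(\tau)=(mg)\cdot h(\tau)$. So we obtain a local family on $Y$, and a unitary $u(Y)$.

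Changing one color multiplies $u(Y)$ by a unitary supported in a ball of radius $2\rho$. This unitary is computed in a single simplex, so it fixes $\Psi_Y$ by condition 4. The first value of $u(Y)$ is $1$ and the last is $\zeta^{m^D}=\zeta$. Hence $\zeta=1$.
\end{proof}

\subsection{Commutators and phases}

We map two simpler objects into $\GG^0$. The first describes commutators. Let $F^{\rm per}$ be the group of periodic elements of $\widehat F_0$, and let $\cZ$ be the kernel of $\sigma$ on it. Thus $\cZ$ is the torsion-free group of periodic relations among stabilizers. Put
\[
\XX_k=(F^{\rm per})^{k+1}/\cZ,
\]
with $\cZ$ embedded diagonally. This simplicial abelian group is a $K(\cZ,1)$. By Lemma \ref{lem:products}, its vertices are the periodic symmetries. A simplex $x=(f_0,\dots,f_k)$ and a coloring $c$ determine a symmetry $x^c=\sigma f^c$, where $f^c(\lambda)=f_{c(\lambda)}(\lambda)$. Changing one color changes $x^c$ by an element of $L$.

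Define $\XX'$ in the same way. Then $(x,x')\mapsto(c\mapsto u_{x^c,x'^c})$ is an equivariant simplicial map
\begin{equation}\label{eq:comm}
\XX\wedge\XX'\to\GG^0 .
\end{equation}
Condition 4 holds because the homomorphism \eqref{eq:hom} is trivial on commutators.

The second object describes phases. Fix a translation invariant ordered triangulation of $\mathbb R^D$ with vertex set $\Lambda$. Let $C_\bullet$ be its complex of periodic chains with coefficients in $\frac1n\ZZ/\ZZ$. Let $\UU_k$ be the group of chain maps from the oriented chain complex of $\Delta^k$ to $C_\bullet$. By Poincar\'e duality, the $j$-th homology of $C_\bullet$ is the direct limit of $\H^{D-j}(\mathbb R^D/\Gamma;\ZZ/n)$ over finite index subgroups $\Gamma$. Passing to $n\Gamma$ kills cohomology of positive degree, so $\UU$ is a $K(\ZZ/n,D)$.

For $a\in\UU_k$ and a coloring $c$, put
\begin{equation}\label{eq:trace}
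u^c(B)=\e\Big(\sum_\tau(-1)^{\dim\tau}\big(\text{coefficient of $\tau$ in }a(c_*\tau)\big)\Big).
\end{equation}
The sum runs over simplices whose first vertex lies in $B$, and $c_*$ is the map of oriented chains induced by $c$. If $c$ and $c'$ differ at one site, then $c_*$ and $c'_*$ are related by a chain homotopy which vanishes on all but finitely many simplices. The alternating trace of $a(c_*-c'_*)$ is then zero, which is condition 4. So \eqref{eq:trace} defines an equivariant map $\UU\to\GG^0$. A vertex $a$ is a periodic function on $\Lambda$, and it is sent to $B\mapsto\e(\sum_{\lambda\in B}a(\lambda))$.

The two maps meet at periodic crossings. If $(x,x',\Gamma)$ has phase $\theta$, then
\begin{equation}\label{eq:edge}
u^c(B)=\prod_{g\in\Gamma,\ c(g)=0}u_{x,x'}(B\cap(g+O))\prod_{g\in\Gamma\cap B,\ c(g)=1}\e(\theta)
\end{equation}
is a $\Gamma$-invariant element of $\GG_1$. By \eqref{eq:factor}, it joins the image of $(x,x')\in\XX\wedge\XX'$ to the image of $\theta1_\Gamma\in\UU$.

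\subsection{Proof of Proposition \ref{prop:linear}}

For a pointed simplicial set $\WW$, let $\tZ\WW$ be the reduced free abelian group on it. If $\Lambda$ acts on $\WW$ and a vertex $w$ is fixed by $\Gamma$, let $[w]_\Gamma\in\cS(\tZ\WW)$ be the class of the invariant vertex $\sum_{g\in\Lambda/\Gamma}[gw]$. Vertices joined by a $\Gamma$-invariant edge have the same class. Let $p>D$ be a prime, and let $t$ be a positive integer which is a primitive root modulo $p$. Put $\theta=\sum_k\theta_k$ and
\[
\xi=\sum_k[(x_k,x_k')]_{\Gamma_k}\in\cS\big(\tZ(\XX\wedge\XX')\big).
\]

Let $\mathbb N$ be the kernel of the surjection $\tZ(\XX\wedge\XX')=\tZ\XX\otimes\tZ\XX'\to\XX\otimes\XX'$. By \eqref{eq:corr} and Lemma \ref{lem:sections}, $\xi$ comes from $\cS(\mathbb N)$. The homology of a torsion-free abelian group is its exterior algebra, so
\[
\pi_j(\tZ\XX\otimes\tZ\XX')=\bigoplus_{a+b=j,\ a,b\ge1}\textstyle\bigwedge^a\cZ\otimes\bigwedge^b\cZ' .
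\]
The only homotopy group of $\XX\otimes\XX'$ is $\cZ\otimes\cZ'$, in degree two. Hence $\pi_j\mathbb N$ is the displayed group for $j\ge3$, and it vanishes for $j\le2$. The operator $\beta$ induced by $(x,x')\mapsto(tx,tx')$ acts on $\pi_j\mathbb N$ as $t^j$. By Lemma \ref{lem:sections},
\[
P(\beta)\xi=0,\qquad\text{where}\quad P(X)=\prod_{j=3}^D(X-t^j)=\sum_ma_mX^m .
\]

The class $\beta^m\xi$ comes from the periodic crossings $(t^mx_k,t^mx_k',\Gamma_k)$, whose phases are $t^{2m}\theta_k$. Apply \eqref{eq:comm} and use the edges \eqref{eq:edge}. We find that
\[
\sum_{m,k}a_m\,[t^{2m}\theta_k1_{\Gamma_k}]_{\Gamma_k}\in\cS(\tZ\UU)
\]
maps to zero in $\cS(\tZ\GG^0)$. Its image in $\cS(\UU)$ is the constant function $P(t^2)\theta$. The kernel of $\tZ\UU\to\UU$ has no homotopy in degrees up to $D$, by the Hurewicz theorem. So $\cS(\tZ\UU)\to\cS(\UU)$ is injective, and the displayed element equals $[P(t^2)\theta1_\Lambda]_\Lambda$.

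Put $\zeta=\e(P(t^2)\theta)$. We have shown that the invariant vertex $B\mapsto\zeta^{|B|}$ has zero class in $\cS(\tZ\GG^0)$. By Lemma \ref{lem:hurewicz}, its $M$-th power is trivial in $\cS(\GG)$ for some $M$ prime to $p$. Lemma \ref{lem:torus} gives $MP(t^2)\theta=0$. Finally, $t^2-t^j$ is prime to $p$ for $3\le j\le D$. So the order of $\theta$ is prime to $p$.\qed

\section{Rigidity theorem}

We now assemble the maps $\nu$ and $\mu$ into a single map of lattices. For $\Gamma$-invariant series $x,y$, let $\omega_\Gamma(x,y)\in\QQ$ be the sum of the on-site pairings of $x$ and $y$ over a fundamental domain of $\Gamma$. The first step is to express matrix elements of $\nu$ and $\mu$ through periodic crossings.

\begin{lem}\label{lem:periodize}
Let $q'\in Q'^i$ and let $\chi$ be a periodic character of $Q^i$. There is a periodic crossing $(x,x',\Gamma)$ such that
\[
\theta_\Gamma(x,x')=\chi(\nu q'),\qquad\omega_\Gamma(x,\phi x')\equiv\chi(\phi_*q')\pmod\ZZ
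\]
for all $\phi:L'\to L$. For $q\in Q^i$ and a periodic character $\chi'$ of $Q'^i$, the same holds with right hand sides $\chi'(\mu q)$ and $\chi'(\phi^\dagger_*q)$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:periodic}, $\chi$ is induced by a periodic functional $\widetilde\chi:K^s\to\QQ$ which is integral on coboundaries. Define a rational series $y$ by $\omega_0(y,v)=\widetilde\chi(\delta v)$, with $\delta$ extended to $\Pi\otimes\QQ$. If $v\in L$, then $\delta v$ is a coboundary. So $y$ is a planar symmetry, and $\langle y,\cdot\rangle=\chi$. Choose a transversal $x_0'$ with $\partial x'_0=q'$, so that $\theta(y,x_0')=\chi(\nu q')$.

Take a slab $S_k$ which contains the $3r$-neighborhood of the support of $y$ and determines the operator $\delta'$. Let $V_1\subset V$ be a finite index subgroup which fixes $\widetilde\chi$ and $y$, and is so sparse that the $V_1$-translates of $(x_0')_{S_k}$ are far apart. Put $x_1'=\sum_{g\in V_1}gx_0'$.

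The symmetry $x'_1$ defines a character of the module of $V_1$-coinvariants of $\Pi'/L'$. Elements supported in $S_k$ have finite image in this module. By Lemma \ref{lem:periodic}, some periodic character has the same restriction to that image. Lift it to a periodic, $V_1$-invariant symmetry $x'$. Taking the period in the first $s$ directions large enough, we can choose the lift equal to $x_1'$ on $S_k$.

Let $V_2\subset\ZZ^s\times0$ be a sparse subgroup of finite index which fixes $x'$. Put $\Gamma=V_1\oplus V_2$ and $x=\sum_{g\in V_2}gy$. The overlap of $x$ and $x'$ consists of the $\Gamma$-translates of the overlap of $y$ and $x_0'$. So we have a periodic crossing with $\theta_\Gamma(x,x')=\theta(y,x'_0)=\chi(\nu q')$.

Now regard $V_1$-invariant series as series on $\Lambda/V_1$. Then $\omega_\Gamma(x,\phi x')=\widetilde\chi(\delta\phi x')$, where $\delta\phi x'$ is a cocycle of $K\otimes_A\ZZ[\Lambda/V_1]$. The sequences \eqref{eq:MV} have analogues for $\Lambda/V_1$, so $\delta$ is again a composite of connecting maps. Therefore $\delta\phi x'$ is cohomologous to $\phi\delta'x'=\phi\delta'x_1'$. The latter is the image of $\phi\delta'x_0'$, which represents $\phi_*q'$. This proves the congruence.

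For the last statement, interchange the codes in the construction and then replace $x$ by $-x$. The signs agree by \eqref{eq:numu} and the identity $\omega'_\Gamma(x',\phi^\dagger x)=-\omega_\Gamma(x,\phi x')$.
\end{proof}

\begin{prop}\label{prop:phi}
Suppose that $\psi$ is as in Section 5, and that the charge modules of both codes are killed by an integer with no prime factor at most $D$. Then there is a module map $\phi:L'\to L$ with $\phi_*=\nu$ and $\phi^\dagger_*=\mu$ on all charge modules.
\end{prop}
\begin{proof}
The collections $(\phi_*,\phi_*^\dagger)$ form a submodule of the finitely generated module
\[
\mathcal N=\bigoplus_i\Hom_A(Q'^i,Q^i)\oplus\overline{\Hom_A(Q^i,Q'^i)} .
\]
Suppose that $(\nu,\mu)$ does not lie in it. By Lemma \ref{lem:periodic}, some periodic character $\Xi$ of $\mathcal N$ vanishes on this submodule and not on $(\nu,\mu)$. Evaluation on generators embeds $\mathcal N$ in a finite sum of charge modules and their conjugates. Extending $\Xi$, we write it as a finite sum of terms $f\mapsto\chi(fq')$ and $f\mapsto\chi'(fq)$. Lemma \ref{lem:periodize} gives periodic crossings $(x_k,x'_k,\Gamma_k)$ such that
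\[
\sum_k\theta_k=\Xi(\nu,\mu)\ne0,\qquad\eta(\phi):=\sum_k\omega_{\Gamma_k}(x_k,\phi x_k')\in\ZZ\quad\text{for all }\phi .
\]

We next cancel $\eta$ by crossings of zero phase. The module $\Hom_A(L',L)$ consists of the cocycles of degree zero in the complex $\Hom_A(L',K)$. By Lemma \ref{lem:periodic}, $\eta$ extends to a periodic integral functional on $\Hom_A(L',F_0^*)$. As an abelian group with an action of $\Lambda$, this module is a sum of copies of $\overline{L'}$, one for each generator $l_j$, and $\phi$ has components $\phi^\dagger l_j$. Hence there are periodic $w_j\in\cX'$ with
\[
\eta(\phi)=\sum_j\omega_0'(\phi^\dagger l_j,w_j)=\sum_j\omega_\Gamma\Big(\sum_{g\in\Gamma}gl_j,\ \phi w_j\Big),
\]
where $\Gamma$ is any finite index subgroup fixing all $w_j$. For sparse $\Gamma$, the triple $(-\sum_{g\in\Gamma}gl_j,w_j,\Gamma)$ is a periodic crossing. Its phase is zero by Lemma \ref{lem:eigen}. Adding these crossings to the list, we may assume that $\eta=0$.

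Every matrix over $\QQ[\Lambda]$ has a nonzero integer multiple which maps $L'$ to $L$. So $\eta$ vanishes on all such matrices. Evaluating it on matrices with a single monomial entry gives \eqref{eq:corr}. By Proposition \ref{prop:linear}, the order of $\Xi(\nu,\mu)$ has no prime factor greater than $D$. By assumption it has no other prime factor, which is a contradiction.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\fC,\fC'$ be Lagrangian codes on $\ZZ^D$ in their standard ground states. Suppose that every prime factor of every qudit dimension exceeds $D$. No condition is imposed on the dimensions of ancillas.
\begin{enumerate}
\item There is a reduction from $\fC$ to $\fC'$ if and only if $L'$ embeds isometrically in $L\oplus\hyp^k$ for some $k$.
\item The codes are equivalent if and only if there is an isometry $L\oplus U\cong L'\oplus U'$, where $U,U'$ are finitely generated projective $A$-modules with unimodular anti-Hermitian forms. In that case the self-dual complexes $K$ and $K'$ are homotopy equivalent.
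\end{enumerate}
\end{theorem}
\begin{proof}
Call an $A$-valued anti-Hermitian form \emph{split} if it is the pullback of the form on some $\hyp^k$ along a module map. Split forms are closed under sums and differences. Every anti-Hermitian matrix over $A$ is of the form $b-b^\dagger$, because $\Lambda$ is torsion-free. So every form pulled back from a finitely generated free module is split. In this proof $n$ is an odd common multiple of the qudit dimensions of the two codes, not counting ancillas.

1. $\Longrightarrow$: Take $\phi$ from Proposition \ref{prop:phi} and put $u=\phi^\dagger\phi$. By Theorem \ref{thm:charges}, $1-u$ vanishes on all charge modules. Hence some power $(1-u)^m$ is null-homotopic on $K'$, and on $L'$ it factors through the free module $F_0'$. Multiplication by $n$ on $L'$ also factors through a free module, namely $\Pi'$.

As $n$ is odd, the binomial series gives an integer polynomial $g$ with $Xg(X)^2\equiv1$ modulo $n$ and $(1-X)^m$. Replace $\phi$ by $\phi\,g(u)$. Now $1-\phi^\dagger\phi=ab$, where $b:L'\to F$, $a:F\to L'$, and $F$ is finitely generated and free. Consider the form
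\[
\Delta(v,w)=\omega'(v,w)-\omega(\phi v,\phi w)=\omega'(v,abw).
\]
The form $2\Delta(v,w)=\omega'(v,abw)+\omega'(abv,w)$ is pulled back from $F^*\oplus F$ along $(a^\dagger,b)$. The form $n^2\Delta$ is the restriction of the form $\Delta(nv,nw)$ on $\Pi'$. Both are split, hence so is $\Delta$. If $\Delta$ is pulled back along $\kappa:L'\to\hyp^k$, then $(\phi,\kappa)$ is an isometric embedding.

$\Longleftarrow$: Regard $\hyp^k$ as the lattice of $k$ qudits of dimension one, and absorb it in $L$. The embedding $\iota:L'\to L$ extends to a map $\Pi'\to\frac1n\Pi$. The module $\frac1n\Pi$ labels Pauli operators on qudits of dimensions $n^2n_j$. Encode each original qudit in the larger one, as the subspace fixed by $W(v)$ for $v\in\Pi^\perp$. This is the padding operation of \cite{GKP,WWSBH,Song2}. It requires only ancillas and on-site unitaries, and it produces the standard state of the same lattice $L$.

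If $v\in\Pi'$ is a basis vector belonging to a qudit of dimension $n_j'$, define
\[
\alpha(W(v))=W(\iota v)\,W(n'_j\iota v)^{-1/n'_j} .
\]
The root is taken by functional calculus, with the root of $1$ equal to $1$. Since $n_j'v\in\Pi'^\perp\subset L'$, the second factor commutes with $W(\iota\Pi')$ and fixes $\Psi$. So these unitaries have the orders and commutation relations of clock and shift matrices. They define a translation invariant homomorphism of finite range, and $\alpha(W(v))\Psi=W(\iota v)\Psi$ for all $v\in\Pi'$. Thus $\psi\circ\alpha=\psi'$.

2. Suppose that the codes are equivalent. As $L'$ is self-dual, the embedding in part 1 splits orthogonally, so $L\oplus\hyp^k\cong L'\oplus U'$ with $U'$ self-dual. By Theorem \ref{thm:charges} and the Noetherian property, $\Ext^j_A(U',A)=0$ for all $j>0$. Since $U'$ has finite projective dimension, it is projective. Conversely, the form on a projective module is pulled back from a free one, hence split. So $U$ and $U'$ embed isometrically in sums of hyperbolic planes, and part 1 gives both reductions. Finally, projective summands contribute only contractible summands to $K$.
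\end{proof}

The reduction constructed in the proof sends each Pauli operator to a Pauli operator times a function of stabilizers. On the subspace where those stabilizers are satisfied, it is the Clifford map $\iota$. In this sense the theorem replaces an arbitrary circuit by a linear one.

\begin{rmk}\label{rmk:coarse}
Any ground state differs from the standard one by a periodic character of $L/\Pi^\perp$. By Lemma \ref{lem:periodic}, the two are related by a periodic product of on-site Pauli operators. Consequently Theorem \ref{thm:main} holds for arbitrary signs of stabilizers and for periodic reductions, provided that lattices are compared after restriction to some finite index subgroup of $\Lambda$.
\end{rmk}

\section{Examples}

We illustrate the difference between Theorems \ref{thm:charges} and \ref{thm:main} with CSS codes. Let $R=\FF_p[\Lambda]$, and let $M$ be a bounded complex of finitely generated free $R$-modules. Suppose that $M$ and its $R$-dual $M^*$ have cohomology only in positive degrees. Place qudits on a basis of $M^0$. Take the coboundaries of $M$ and $M^*$ in degree zero as stabilizers of the two types. Exactness in degree zero says that this code is Lagrangian. The non-positive parts of $M$ and $M^*$ form a free resolution of $\Pi/L$ over $R$. Dualizing it gives $K\simeq M\oplus M^*$ in the derived category of $A$.

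\subsection{Gluing which charge modules do not see}

Let $D=5$ and $p\ge7$. Consider the $R$-modules $N_1=\FF_p[z_1^{\pm1},z_2^{\pm1}]$ and $N_2=\FF_p[z_3^{\pm1},z_4^{\pm1}]$, on which the remaining variables act as $1$. Let $c\in\Ext^2_R(N_2,N_1)$ be the pullback of the Koszul extension
\[
0\to N_1\to N_1^2\to N_1\to\FF_p\to0
\]
along the augmentation $N_2\to\FF_p$. Let $M_c$ be a complex with $\H^1=N_1$, $\H^2=N_2$ and extension class $c$. Let $M_0$ be the split complex with the same cohomology. Both modules are complete intersections of codimension three, so both dual complexes have $\H^1=N_2$ and $\H^2=N_1$. The two codes therefore have the same charge modules,
\[
Q^0\cong Q^1\cong N_1\oplus N_2,\qquad Q^2=Q^3=0 .
\]

Let $\Gamma\subset\Lambda$ have finite index, and let $\Gamma_0$ be its intersection with the first coordinate plane $\ZZ^2$. Restrict $c$ to $\ZZ[\Gamma_0]$ and pull it back along the map $\ZZ\to N_2$ which sends $1$ to $1$. The result generates $\H^2(\Gamma_0;\FF_p[\ZZ^2])=\H^2_c(\mathbb R^2;\FF_p)$. So the complex $K$ of the first code does not split over $\ZZ[\Gamma]$, while that of the second does. By Theorem \ref{thm:main} and Remark \ref{rmk:coarse}, no periodic circuit or quantum cellular automaton relates the two ground states, whatever gates and ancillas it uses.

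\subsection{Qubits in six dimensions}

Song \cite{Song2} constructs two Lagrangian CSS codes with $p=2$ and $D=6$ whose ground states are related by a translation invariant circuit, although their complexes $K$ are not isomorphic over $A$. Their charge modules agree, as Theorem \ref{thm:charges} requires. The conclusion of Theorem \ref{thm:main} fails for this pair, so the theorem cannot be extended to all primes.

\appendix

\section{Simplicial groups}

We use basic facts about simplicial groups from \cite{GJ}. The triangulation $\cE$ and the groups $\cS(\mathbb K)$ were defined in Section 5.

\begin{lem}\label{lem:sections}
\begin{enumerate}
\item A short exact sequence $\mathbb K'\to\mathbb K\to\mathbb K''$ of simplicial groups with $\Lambda$-action gives a sequence $\cS(\mathbb K')\to\cS(\mathbb K)\to\cS(\mathbb K'')$ which is exact in the middle.
\item The group $\cS(\mathbb K)$ has a natural filtration by normal subgroups, with quotients indexed by $0\le j\le D$. The $j$-th quotient is a subquotient of a finite power of $\pi_j\mathbb K$, compatibly with equivariant endomorphisms of $\mathbb K$.
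\end{enumerate}
\end{lem}
\begin{proof}
1. A surjection of simplicial groups is a Kan fibration, and $\Lambda$ acts freely on $\cE$. So equivariant homotopies lift.

2. Filter by triviality on the skeleta of $\cE$. A map which is trivial on the $(j-1)$-skeleton determines an element of $\pi_j\mathbb K$ for each orbit of $j$-simplices. This assignment is a homomorphism. If all these elements vanish, the map can be deformed to be trivial on the $j$-skeleton.
\end{proof}

For a pointed simplicial set $\WW$, let $F\WW$ be the reduced free group on it. Milnor's theorem identifies it with $\Omega\Sigma\WW$ up to weak equivalence. Let $F'\WW$ be its commutator subgroup, which is the kernel of $F\WW\to\tZ\WW$. For an integer $t$, let $\varphi$ be the endomorphism of $F\WW$ which raises each generator to the power $t$. The next two lemmas use the classical method of separating homotopy from homology by power maps.

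\begin{lem}\label{lem:weights}
Let $\WW$ be connected, $p$ a prime, and $j<p$. Then $\pi_j(F'\WW)\otimes\ZZ_{(p)}$ is annihilated by $\prod_{b=2}^j(\varphi-t^b)$. For $j\le1$ this means that it vanishes.
\end{lem}
\begin{proof}
The functor $F'$ preserves weak equivalences, since $F$ and $\tZ$ do. First let $\WW$ be a wedge of circles. Then $\pi_jF'\WW$ vanishes for $j\le1$, and it equals $\pi_{j+1}$ of a wedge of two-spheres for $j\ge2$. The map $\varphi$ has degree $t$ on each sphere. By Hilton's theorem \cite{Hilton}, this homotopy group is a sum of groups $\pi_{j+1}(S^m)$ with $m\ge2$. These have no $p$-torsion for $j+1<2p$, by Serre's theorem \cite{Serre}. Rationally the group is spanned by Whitehead products of $j$ two-spheres. So $\varphi$ acts on its localization as $t^j$.

In general we may assume that $\WW$ has one vertex. Its Kan loop group is a simplicial group which is free in each degree. So $\WW$ is weakly equivalent to the diagonal of a simplicial object $\WW_\bullet$ whose terms are classifying spaces of free groups, hence wedges of circles up to weak equivalence. The functor $F'$ commutes with diagonals. Quillen's spectral sequence \cite{Quillen} for a bisimplicial group,
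\[
\pi_a\big(k\mapsto\pi_bF'\WW_k\big)\Rightarrow\pi_{a+b}F'\WW,
\]
gives a filtration of $\pi_jF'\WW$. After localization, its quotients vanish for $b\le1$, and $\varphi$ acts on the others as $t^b$ with $2\le b\le j$.
\end{proof}

\begin{lem}\label{lem:hurewicz}
Let $\mathbb K$ be a connected simplicial group with $\Lambda$-action, and let $u$ be an invariant vertex such that $[u]=0$ in $\cS(\tZ\mathbb K)$. For every prime $p>D$ there is an integer $M$ prime to $p$ such that $u^M$ is trivial in $\cS(\mathbb K)$.
\end{lem}
\begin{proof}
Let $t$ be a primitive root modulo $p$. Let $w\in\cS(F\mathbb K)$ be the class of the generator $u$. By Lemma \ref{lem:sections}, $w$ lies in the image of $\cS(F'\mathbb K)$. This image inherits a $\varphi$-invariant filtration $J_0\supset J_1\supset\dots\supset J_{D+1}=1$. As $F'\mathbb K$ is connected, $J_0=J_1$, and all quotients are abelian.

Suppose that $w^M\in J_j$ with $M$ prime to $p$, and let $z$ be its class in $J_j/J_{j+1}$. Since $\varphi(w)=w^t$, we have $\varphi z=tz$. By Lemma \ref{lem:weights}, the element $\prod_{b=2}^j(t-t^b)\,z$ has finite order prime to $p$. The factors $t-t^b$ are prime to $p$ because $2\le b\le D<p$. So a further power of $w$, with exponent prime to $p$, lies in $J_{j+1}$. After finitely many steps we get $w^M=1$ with $M$ prime to $p$. Now apply the homomorphism $F\mathbb K\to\mathbb K$ which is the identity on generators.
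\end{proof}

\end{document}
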